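\documentclass[a4paper]{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\|#1\|}
\DeclareMathOperator{\divg}{div}

\begin{document}

\title[Touchdown for higher order thin-film equations]{Finite-time touchdown for thin-film equations of sixth and higher order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Thin-film equation, elastohydrodynamics, contact, positivity, entropy estimates}

\begin{abstract}
We consider the equation $\partial_th=\divg(h^n\nabla(-\Delta)^mh)$ on the $d$-dimensional torus. For $m=2$ it describes a viscous film beneath an elastic plate. Since the work of Bernis and Friedman it has been known that positive solutions stay positive if $n$ is large. We prove a converse. For the sixth order equation and every $0<n<\frac52$, there are smooth positive data for which the film touches down in finite time without any forcing. This includes the Darcy and Navier slip mobilities. For $m>2+\frac d2$ we show that positivity is preserved if and only if $n\geq 2+\frac d2$. In one dimension the exponent $\frac52$ is therefore sharp for all equations of order at least eight. The proof compares the solution with an equilibrium of the obstacle problem. In the sixth order case it relies on a new curvature estimate that is uniform in the size of the gap.
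\end{abstract}

\maketitle

\section{Introduction}
Thin layers of viscous fluid beneath an elastic sheet occur in the oxidation of silicon \cite{King} and in the intrusion of magma under rock \cite{HBD,LPN}. Their thickness is governed by a parabolic equation of sixth order, whose mobility vanishes like a power $h^n$ of the thickness. No maximum principle is available, so only the degeneracy of the mobility can keep the sheet away from the substrate. This paper addresses the question of how much degeneracy is needed. We show that for every $n<\frac52$ an initially positive solution can reach zero in finite time (Theorem~\ref{thm:six}). For equations of higher order we determine the exact threshold (Theorem~\ref{thm:sharp}).

The mathematical theory goes back to Bernis and Friedman \cite{BF}, who treated the one-dimensional equations of every order $2m+2$. Their entropy argument gives strict positivity for $n\geq4$ if $m=1$, for $n\geq\frac83$ if $m=2$, and for $n\geq\frac52$ if $m\geq3$. Most later work concerns the capillary case $m=1$. There, positivity was extended to $n\geq\frac72$ in \cite{BBD,BBDK}, and loss of positivity was proved for $n<\frac12$ in \cite{BBD}. Numerical and asymptotic studies of touchdown can be found in \cite{ABB,BBDK}. Pinch-off in finite or infinite time under an external pressure was proved for $n=1$ in \cite{CENV}. For the sixth order equation we refer to \cite{FK} for a formal analysis and to \cite{BM} for a derivation from a fluid-structure system. We know of no earlier proof of finite-time touchdown for $m\geq2$ and $n\geq1$.

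The same question has been studied for the Navier-Stokes equations. Under no-slip conditions, which correspond to $n=3$, a beam does not reach the bottom in finite time. This is due to Grandmont and Hillairet \cite{GH} for damped beams and to Liu \cite{Liu} for undamped ones. With Navier slip, which corresponds to $n=2$, a rigid sphere can hit a wall \cite{GHW}. Tawri and Ward \cite{TW} obtained contact for a damped beam with slip, driven by prescribed flux and pressure data. In our examples the system is closed, and the contact is caused by the elastic energy alone.

\subsection{The equation}
Let $\T=(\R/4\Z)^d$, which we identify with $[-2,2)^d$. Any other period is obtained by rescaling $x$ and $t$. We write $B_a$ for the ball of radius $a$ around the origin. The thickness $h$, the flux $q$ and the pressure $p$ satisfy
\begin{equation}\label{eq}
\partial_th+\divg q=0,\qquad q=-M(h)\nabla p,\qquad p=(-\Delta)^mh,\qquad h(0)=h_0.
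\end{equation}
The mobility $M$ is smooth and positive on $(0,\infty)$. We assume that for some $n>0$ and $\Lambda\geq1$
\begin{equation}\label{mob}
\Lambda^{-1}s^n\leq M(s)\leq\Lambda s^n,\qquad 0\leq sM'(s)\leq\Lambda M(s)\qquad\text{for }0<s\leq1.
\end{equation}
Besides $M(h)=h^n$, this covers $M(h)=h^3+6\ell h^2$ with $n=2$, the mobility for Navier slip with slip length $\ell>0$ on both walls. The Darcy (Hele-Shaw) case is $n=1$. We consider two situations:
\[
\text{(S)}\quad d=1,\ m=2;\qquad\qquad\text{(H)}\quad d\geq1,\ m\in\mathbb N,\ m>2+\tfrac d2.
\]
A smooth positive $h_0$ generates a unique smooth positive solution on a maximal interval $[0,T_*)$. If $T_*<\infty$, then $\min h(t)\to0$ as $t\to T_*$; see Lemma~\ref{lem:basic}.

\subsection{Main results}
Our first theorem concerns the elastic plate.

\begin{theorem}\label{thm:six}
Let $d=1$ and $m=2$, and assume \eqref{mob} with $0<n<\frac52$. Then there is a strictly positive $h_0\in C^\infty(\T)$ for which $T_*<\infty$. As $t\to T_*$, the solution converges in $C^2(\T)$ to a function $h_*$ such that, for some $c>0$,
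\[
h_*(0)=0\qquad\text{and}\qquad h_*(x)\geq c|x|^2\quad\text{on }\T.
\]
\end{theorem}

The second theorem settles the positivity problem whenever the energy controls the curvature.

\begin{theorem}\label{thm:sharp}
Let $m>2+\frac d2$ and assume \eqref{mob}. Then $T_*=\infty$ for all smooth positive data if and only if
\[
n\geq 2+\frac d2.
\]
For $0<n<2+\frac d2$ there is a solution with all the properties listed in Theorem~\ref{thm:six}.
\end{theorem}

\begin{remark}[Other geometries]
Our solutions are even in each variable, so their odd normal derivatives vanish on the boundary of $(-2,2)^d$. They therefore also solve the no-flux boundary value problem of \cite{BF}, with touchdown at an interior point. Solutions depending on one variable give touchdown along a hyperplane for all $d\geq1$, $m\geq2$ and $0<n<\frac52$.
\end{remark}

\begin{remark}[On the exponent in Theorem~\ref{thm:six}]
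By Proposition~\ref{prop:pos}, touchdown with bounded curvature is impossible for $n\geq\frac52$. Hence the range in Theorem~\ref{thm:six} is optimal for its conclusion. We do not decide whether the sixth order equation admits touchdown with unbounded curvature for $\frac52\leq n<\frac83$.
\end{remark}

\subsection{Novelty and significance}
The entropy of Bernis and Friedman is normally used to exclude touchdown. Here it is used to force it. We start near a profile $U$ that is pressed onto the substrate at a single point, so that $(-\Delta)^mU$ is locally a positive Dirac mass. For a beam, $U=x^2+\vartheta|x|^3/12$. Such a profile is locally a minimizer of the energy among \emph{non-negative} functions, and a solution that stays positive is therefore trapped near it. On the other hand, the point force feeds entropy into the gap at a fixed rate. A parabolic gap can hold only a finite amount of entropy if $n<2+\frac d2$, and this gives a contradiction. No similarity solution or spectral information is needed.

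Two regularity estimates make this argument rigorous. The first, Lemma~\ref{lem:gain}, shows that the gap cannot dissipate the entropy it receives. It uses the viscous dissipation to control more derivatives of the elastic wall than the energy does. This technique was used in \cite{MS} for shells away from contact; we need a weighted version that is uniform up to contact.

The second estimate is the main difficulty in the sixth order case. There the energy does not prevent the gap from losing its parabolic shape. We propagate a bound on the dissipation rate, whose evolution contains a singular term whenever the gap opens. To control it, we observe that a small gap which opens quickly must have accelerated shortly before, since it was positive in the past. This is a version in the time variable of Glaeser's inequality \cite{Gla}.

{\bf Outline of the paper:} Section~\ref{sec:sol} collects the basic identities and introduces the initial data. Section~\ref{sec:reg} shows that the gap remains parabolic. In Section~\ref{sec:loc} we estimate the distance of a positive solution from $U$. Both theorems are proved in Section~\ref{sec:touch}.

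\section{Classical solutions}\label{sec:sol}
\subsection{Energy and entropy}
We assume (S) or (H) throughout. Smooth positive solutions conserve $\int h\,dx$ and satisfy
\begin{equation}\label{energy}
\frac{d}{dt}\,\frac12\int_\T|\nabla^mh|^2\,dx=-D,\qquad D(t):=\int_\T\frac{|q|^2}{M(h)}\,dx.
\end{equation}

\begin{lemma}\label{lem:basic}
A smooth positive $h_0$ generates a unique maximal smooth positive solution of \eqref{eq}. Let $k=1$ in case (S) and $k=2$ in case (H). There are $C,\kappa>0$, depending on $h_0$ only through an upper bound for $\norm{h_0}_{H^m}$, such that
\begin{equation}\label{basic}
\sup_{t<T_*}\norm{h(t)}_{H^m}+\int_0^{T_*}D\,dt\leq C,\qquad \norm{h(t)-h(t')}_{C^k}\leq C|t-t'|^\kappa.
\end{equation}
If $T_*<\infty$, then $\min h(t)\to0$ as $t\to T_*$.
\end{lemma}

\begin{proof}
Local existence and uniqueness are classical, since the equation is uniformly parabolic for positive $h$; see \cite{BF,Eid}. The first bound follows from \eqref{energy}. In particular $M(h)$ is bounded, so $\norm{q}_{L^2}^2\leq CD$. Hence
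\[
\norm{h(t)-h(t')}_{L^2}^2=\int_{t'}^t\int_\T q\cdot\nabla\big(h(t)-h(t')\big)\,dx\,d\tau\leq C|t-t'|^{1/2}.
\]
Interpolation with the $H^m$ bound gives the second estimate. Thus $h$ and $\nabla h$ are H\"older continuous in space and time up to $T_*$. If $h$ stayed bounded from below, then \eqref{eq} would be a linear, uniformly parabolic equation in non-divergence form with H\"older coefficients. Schauder estimates \cite{Eid} would then allow us to continue the solution beyond $T_*$.
\end{proof}

Given an upper bound $A$ for $h$, the entropy density is
\begin{equation}\label{G}
G(s)=\int_s^A\frac{\sigma-s}{M(\sigma)}\,d\sigma,\qquad 0<s\leq A.
\end{equation}
It satisfies $G\geq0$, $G'\leq0$ and $G''=1/M$. The next statement is the argument of \cite{BF}, which we recall for completeness.

\begin{proposition}\label{prop:pos}
Let $n\geq2+\frac d2$. If $\nabla^2h$ is bounded on $[0,T_*)\times\T$, then $T_*=\infty$. In case (H) this applies to every solution.
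\end{proposition}

\begin{proof}
We have $\frac d{dt}\int G(h)=-\int\nabla p\cdot\nabla h=-\int|\nabla^{m+1}h|^2\leq0$. Let $\mu=\min h(t)$ be attained at $x_0$. Then $h\leq\mu+C|x-x_0|^2$, while $G(s)\geq cs^{2-n}$ for small $s$. For small $\mu$ we obtain
\[
\int_\T G(h_0)\,dx\geq c\int_{B_c}(\mu+C|x|^2)^{2-n}\,dx.
\]
The right hand side diverges as $\mu\to0$, because $2(n-2)\geq d$. In case (H), $\nabla^2h$ is bounded by \eqref{basic}.
\end{proof}

\subsection{The equilibrium and the initial data}
From now on $0<n<2+\frac d2$. Let $\Phi$ be the fundamental solution of $(-\Delta)^m$ on $\R^d$. It is a multiple of $|x|^{2m-d}$ for odd $d$ and of $|x|^{2m-d}\log|x|$ for even $d$. In case (S), $\Phi=|x|^3/12$. In both cases
\begin{equation}\label{Phi}
\Phi\in H^{m+1}_{\rm loc}\cap W^{3,\infty}_{\rm loc},\qquad\Phi(0)=0,\qquad\nabla\Phi(0)=0.
\end{equation}
We fix the following functions.
\begin{itemize}
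\item $V\in C^\infty(\T)$ is even in each variable, positive away from the origin, and equal to $|x|^2$ on $B_1$.
\item $\chi\in C_c^\infty(B_2)$ is radial, with $0\leq\chi\leq1$ and $\chi=1$ on $B_1$.
\item $\eta\in C_c^\infty(B_1)$ is a radial, radially non-increasing mollifier. We put $\eta_\lambda=\lambda^{-d}\eta(\cdot/\lambda)$ and $\Phi_\lambda=\Phi*\eta_\lambda$.
\end{itemize}
The data depend on two parameters $\lambda$ and $\eps$, where
\begin{equation}\label{param}
0<\lambda\leq\tfrac12,\qquad\vartheta=\vartheta_0\,\lambda^{(3/2-n)_+},\qquad0<\eps\leq\vartheta\lambda^2.
\end{equation}
The constant $\vartheta_0\in(0,1)$ is fixed in the next lemma. We define
\begin{equation}\label{data}
U=V+\vartheta\chi\Phi,\qquad h_0=V+\vartheta\chi\big(\Phi_\lambda-\Phi_\lambda(0)\big)+\eps.
\end{equation}
Since $m\geq2$, we have
\begin{equation}\label{equil}
(-\Delta)^mU=\vartheta\delta_0\quad\text{in }B_1.
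\end{equation}
All constants $c,C$ below may depend on $d$, $m$, $M$, $\vartheta_0$ and the fixed functions. They never depend on $\lambda$, $\eps$ or a lower bound for $h$.

\begin{lemma}\label{lem:data}
If $\vartheta_0$ is small enough, the following holds.
\begin{enumerate}
\item[(a)] $\norm{U}_{H^{m+1}}+\norm{h_0}_{H^m}\leq C$. Both $U$ and $h_0-\eps$ are bounded from below by $c|x|^2$ on $\T$. Moreover $|\nabla^2h_0-2I|\leq\frac12$ on $B_1$, in the operator norm.
\item[(b)] $\norm{h_0-U}_{H^m}\leq C\vartheta\lambda$, and $|h_0-\eps-U|\leq C\vartheta\lambda|x|^2$ on $B_1$.
\item[(c)] In case (S), $x\,\partial_x^5h_0\leq0$ on $B_1$, and $D(0)\leq K_0$ with $K_0$ independent of $\lambda$ and $\eps$.
\end{enumerate}
\end{lemma}

\begin{proof}
The functions $\chi\Phi$ and $\chi(\Phi_\lambda-\Phi_\lambda(0))$ are bounded in $H^{m+1}\cap C^2$ and vanish at the origin together with their gradients. This gives (a). By \eqref{Phi}, $\Phi_\lambda-\Phi$ is of order $\lambda$ in $H^m(B_2)$ and in $C^2(B_2)$, which gives (b).

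In case (S) we have $\partial_x^5h_0=\vartheta\eta_\lambda'$ on $B_1$, and $\partial_x^5h_0$ is uniformly bounded outside $B_1$. On the support of $\eta_\lambda$ we have $h_0\leq C\lambda^2$. Therefore $D(0)\leq C(1+\vartheta^2\lambda^{2n-3})$, which is bounded by the choice of $\vartheta$.
\end{proof}

For the rest of the paper, $h$ is the solution with datum \eqref{data}. By uniqueness it is even in each variable, so $\nabla h(t,0)=0$. We write
\[
r(t)=h(t,0)^{1/2},\qquad\varrho(t,x)=\big(r(t)^2+|x|^2\big)^{1/2}.
\]

\section{The regularity result}\label{sec:reg}
We show that the gap keeps its parabolic shape on a uniform time interval, however thin it becomes.

\begin{theorem}\label{thm:reg}
There are $T_0,\lambda_0\in(0,\frac12]$ and $\kappa>0$ with the following property. If $\lambda\leq\lambda_0$, then for all times $t,t'<T_1:=\min\{T_0,T_*\}$ we have $r\leq\frac14$ and
\begin{gather}
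|\nabla^2h-2I|\leq1\ \text{ on }B_{1/2},\qquad c\varrho^2\leq h\leq C\varrho^2\ \text{ on }\T,\label{parab}\\
\norm{h(t)-h(t')}_{C^2}\leq C|t-t'|^\kappa.\label{C2}
\end{gather}
In case (S) we have in addition $\int_0^{T_1}\norm{\partial_t\partial_x^2h}_{L^2}^2\,dt\leq C$.
\end{theorem}

By Lemmas~\ref{lem:basic} and~\ref{lem:data}, for small $T_0$ and $t<T_1$,
\begin{equation}\label{rsmall}
h\geq c\ \text{ outside }B_{1/2},\qquad r(t)^2\leq\lambda_0^2+CT_0^\kappa.
\end{equation}
Thus $r$ can be made as small as we wish, and we assume $r\leq\frac14$. By Taylor's formula, the first part of \eqref{parab} implies the second. In case (H) the theorem now follows from \eqref{basic} and Lemma~\ref{lem:data}(a).

The rest of this section treats case (S). Primes on functions of $x$ denote $x$-derivatives. Let $T_2$ be the supremum of all $t<T_1$ such that on $[0,t]$
\begin{equation}\label{boot}
|h''-2|\leq1\ \text{ on }B_{1/2},\qquad D\leq K_0+1.
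\end{equation}
By continuity $T_2>0$. We work on $(0,T_2)$, where $M(h)$ is comparable to $\varrho^{2n}$.

\subsection{Estimates for the gap}
We set
\[
b(t)=\partial_th(t,0),\qquad N(t)=\norm{\partial_th''(t)}_{L^2},\qquad N^*(t)=\sup_{0<\tau\leq t}\frac1\tau\int_{t-\tau}^tN.
\]
Then $N\leq N^*$, and the Hardy-Littlewood theorem gives
\begin{equation}\label{HL}
\int_0^t(N^*)^2\leq C_{HL}\int_0^tN^2.
\end{equation}
The function $\partial_th=-q'$ is even and $q$ is odd. Taylor's formula and the Cauchy-Schwarz inequality therefore yield
\begin{equation}\label{taylor}
|\partial_th-b|\leq N|x|^{3/2},\qquad|q+bx|\leq\tfrac12N|x|^{5/2}.
\end{equation}
The resistance of a gap of height $y$, up to distance $s$ from its center, is measured by
\[
i_s(y)=\int_0^s\frac{x^2}{(y+x^2)^n}\,dx.
\]
Note that $i_s(r^2)\geq cr^{3-2n}$ if $r\leq s$.

\begin{lemma}\label{lem:gap}
The following estimates hold on $(0,T_2)$.
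\begin{enumerate}
\item[(i)] If $\beta\geq0$ and $\beta>2n-\frac92$, then $|b|\leq C_\beta\,r^{2n-3-\beta}(1+N)$.
\item[(ii)] If $n<\frac94$, there is a constant $C_1$ such that for all $s\in[r,\frac14]$
\[
b\leq C_1\Big(\frac{r^2}{s^{6-2n}}+\frac{s^{9/2-2n}}{i_s(r^2)}\,N^*\Big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
As in the study of rigid collisions \cite{GHW,Hil}, we test with a squeezing flow. For $0<s\leq\frac14$ let $e_s(x)=x\chi(x/s)$, and put
\[
F_s(t)=-\int\frac{q\,e_s}{M(h)}\,dx=\int\partial_x^5h\,e_s\,dx=-\int h''e_s'''\,dx,\qquad I_s(t)=\int\frac{x\,e_s}{M(h)}\,dx.
\]
The quantity $I_s$ is comparable to $i_s(r^2)$, because $i_{2s}\leq8i_s$. By Lemma~\ref{lem:data}(c) and $\norm{e_s'''}_{L^2}=Cs^{-3/2}$,
\begin{equation}\label{Fs}
F_s(0)\leq0,\qquad\Big|\frac d{dt}F_s\Big|\leq Cs^{-3/2}N.
\end{equation}
From \eqref{taylor} we obtain
\begin{equation}\label{drag}
|bI_s-F_s|\leq CN\int_0^{2s}x^{7/2}\varrho^{-2n}\,dx.
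\end{equation}

To prove (i), take $s=\frac14$. Then $|F_s|\leq C$ by \eqref{basic}, and $I_s\geq cr^{3-2n}$. The integral in \eqref{drag} is at most $r^{-\beta}\int_0^{1/2}\varrho^{7/2-2n+\beta}\,dx\leq C_\beta r^{-\beta}$. This gives (i).

Now let $n<\frac94$. The right hand side of \eqref{drag} is then at most $CNs^{9/2-2n}$ at all times. Fix $t$ and $s\in[r(t),\frac14]$, and put
\[
\tau=s^{6-2n},\qquad E=s^{9/2-2n}N^*(t).
\]
By \eqref{Fs} we have $|F_s(t)-F_s(t')|\leq CE$ whenever $\max\{0,t-\tau\}\leq t'\leq t$. We claim that
\begin{equation}\label{claim}
F_s(t)\leq C\big(\tau^{-1}r^2\,i_s(r^2)+E\big),\qquad r=r(t).
\end{equation}
If $t\leq\tau$, this follows from $F_s(0)\leq0$. So assume that $t>\tau$ and $F_s(t)>0$.

Let $\Sigma(y)=\int_0^yi_s(z)\,dz$. Splitting the integral that defines $i_s$ at $x=r$, we find
\begin{equation}\label{Sigma}
\Sigma(r^2)\leq r^{5-2n}\int_0^1\!\!\int_0^1\frac{x^2\,dx\,dz}{(z+x^2)^n}+2^nr^2\,i_s(r^2)\leq Cr^2\,i_s(r^2).
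\end{equation}
The double integral is finite since $n<\frac52$. For $t'\in[t-\tau,t]$, estimate \eqref{drag} gives
\[
b(t')I_s(t')\geq F_s(t)-CE-Cs^{9/2-2n}N(t').
\]
We multiply by $i_s(r(t')^2)/I_s(t')$, which lies between two positive constants, and obtain
\[
\frac d{dt'}\Sigma\big(h(t',0)\big)\geq cF_s(t)-CE-Cs^{9/2-2n}N(t').
\]
We integrate over $[t-\tau,t]$ and use $\Sigma(h(t-\tau,0))\geq0$. The result is $\Sigma(r^2)\geq c\tau F_s(t)-C\tau E$. Together with \eqref{Sigma} this proves \eqref{claim}.

Finally, $bI_s\leq F_s+CE$ at time $t$ by \eqref{drag}, and (ii) follows.
\end{proof}

Differentiating $D=\int M(h)|p'|^2\,dx$ and using \eqref{eq}, we obtain
\begin{equation}\label{Ddot}
\frac d{dt}D+2N^2=R,\qquad R:=\int_\T\frac{M'(h)}{M(h)^2}\,\partial_th\;q^2\,dx.
\end{equation}

\begin{lemma}\label{lem:cubic}
For every $\delta>0$ there are $r_\delta,C_\delta>0$ such that $R\leq\delta(N^*)^2+C_\delta$ at every time in $(0,T_2)$ at which $r\leq r_\delta$.
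\end{lemma}

\begin{proof}
{\bf Splitting of the integral.} By the Gagliardo-Nirenberg inequality and \eqref{boot},
\begin{equation}\label{GN}
\norm{\partial_th}_{L^\infty}=\norm{q'}_{L^\infty}\leq C\norm{q}_{L^2}^{1/2}\norm{q'''}_{L^2}^{1/2}\leq CN^{1/2}.
\end{equation}
Let $a\in(0,\frac12]$ and assume $r\leq a$. By \eqref{GN}, the set $\{|x|\geq a\}$ contributes at most $C_aN^{1/2}$ to $R$. On $B_a$ we have $h\leq1$, so \eqref{mob} gives $0\leq M'(h)/M(h)^2\leq C\varrho^{-2n-2}$. Hence only points with $\partial_th>0$ need to be considered there. We divide them into
\[
P_1=\{x\in B_a:\partial_th>0,\ b\leq N\varrho^{3/2}\},\qquad P_2=\{x\in B_a:\partial_th>0,\ b>N\varrho^{3/2}\}.
\]

On $P_1$, the inequality $\partial_th>0$ and \eqref{taylor} imply $|b|\leq N\varrho^{3/2}$. Therefore $\partial_th\leq2N\varrho^{3/2}$ and $|q|\leq2N\varrho^{5/2}$. The contribution of $P_1$ is at most
\[
CN^2\int_{B_a}\varrho^{2-2n}|q|\,dx\leq CN^2D^{1/2}\Big(\int_{B_a}\varrho^{4-2n}\,dx\Big)^{1/2}\leq Ca^{5/2-n}N^2.
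\]
We fix $a$ so that this is at most $\frac\delta3N^2$.

Assume that $P_2$ is not empty. On this set $\partial_th\leq2b$ and $|q|\leq2b\varrho$, so its contribution is at most
\[
Cb^3\int_{B_a}\varrho^{-2n}\,dx\leq Cb^3+Cb^3r^{1-2n}\log\frac1r.
\]
By \eqref{GN}, $b^3\leq CN^{3/2}$. In view of Young's inequality, it remains to show that for small $r$
\begin{equation}\label{goal}
b^3r^{1-2n}\leq C\,\frac{1+(N^*)^2}{\log^2(1/r)}.
\end{equation}
Since $P_2\neq\emptyset$, we have $b>Nr^{3/2}$. Then \eqref{taylor} gives $|q|\geq\frac12b|x|$ for $|x|\leq r$, and hence $D\geq cb^2r^{3-2n}$. Thus
\begin{equation}\label{bD}
0<b\leq Cr^{n-3/2}.
\end{equation}

{\bf The case $n\geq\frac94$.} We use Lemma~\ref{lem:gap}(i) with $\beta=2n-\frac92+\frac{5-2n}8$ for two factors of $b$, and \eqref{bD} for the third. This gives
\[
b^3r^{1-2n}\leq Cr^{3n-13/2-2\beta}(1+N)^2=Cr^{(5-2n)/4}(1+N)^2,
\]
which implies \eqref{goal}.

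{\bf The case $n<\frac94$.} Define $s$ by $s^{6-2n}=2C_1r^2/b$. If $s>\frac14$, then $b\leq Cr^2$ and \eqref{goal} is immediate. So let $s\leq\frac14$. By \eqref{bD},
\[
(s/r)^{6-2n}=2C_1r^{2n-4}/b\geq cr^{n-5/2}.
\]
For small $r$ we therefore have $s\geq r$ and $\log(s/r)\geq c\log(1/r)$. In Lemma~\ref{lem:gap}(ii) the first term on the right equals $b/2$. Consequently
\[
b\,i_s(r^2)\leq2C_1s^{9/2-2n}N^*.
\]
Jensen's inequality for the measure $dx/x$ gives
\[
i_s(r^2)\geq2^{-n}\int_r^sx^{3-2n}\,\frac{dx}x\geq2^{-n}(rs)^{3/2-n}\log\frac sr.
\]
Combining the last two estimates and squaring, we arrive at
\[
b^2r^{3-2n}\log^2\frac sr\leq Cs^{6-2n}(N^*)^2\leq C\frac{r^2}b(N^*)^2.
\]
This proves \eqref{goal}.
\end{proof}

\subsection{Closing the estimates: proof of Theorem~\ref{thm:reg}}
Take $\delta=1/C_{HL}$. By \eqref{rsmall} we can choose $\lambda_0$ and $T_0$ so small that $r\leq r_\delta$. We integrate \eqref{Ddot} and use Lemma~\ref{lem:cubic} and \eqref{HL}. After decreasing $T_0$ we obtain
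\begin{equation}\label{Dbound}
D(t)+\int_0^tN^2\leq K_0+C_\delta t\leq K_0+\tfrac12\qquad\text{for }t<T_2.
\end{equation}

Next we improve the curvature bound. For smooth $f$ and $0<s\leq1$,
\begin{equation}\label{point}
|f(x)|\leq Cs^{-1/2}\norm{f}_{L^2}+C\int_x^{x+s}(y-x)^2|f'''(y)|\,dy.
\end{equation}
Indeed, with $k(y)=\frac12(y-x)^2\chi(2(y-x)/s)$, three integrations by parts give $f(x)=-\int_x^\infty(kf'''+k'''f)\,dy$, and $|k'''|\leq C/s$.

For $x\in[0,2]$ and $y\in[x,x+s]$ we have $M(h(t,y))\geq c(y-x)^{2n}$. Hence
\[
\int_x^{x+s}(y-x)^2|\partial_x^5h(t,y)|\,dy\leq CD^{1/2}s^{5/2-n}.
\]
We apply \eqref{point} to the even function $f=h''(t)-h''(t')$ with $t,t'<T_2$. By \eqref{Dbound}, $\norm{f}_{L^2}\leq C|t-t'|^{1/2}$. The choice $s=|t-t'|^{1/2}$ gives
\[
\norm{h''(t)-h''(t')}_{L^\infty}\leq C|t-t'|^{1/4}+C|t-t'|^{(5-2n)/4}.
\]
Together with \eqref{basic}, this is \eqref{C2} on $[0,T_2)$. Taking $t'=0$ and decreasing $T_0$ once more, we find $|h''-2|\leq\frac34$ on $B_{1/2}$. Both inequalities in \eqref{boot} have now been strictly improved, so $T_2=T_1$ by continuity. \qed

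\section{Estimates near the equilibrium}\label{sec:loc}
We return to both cases (S) and (H), assume $\lambda\leq\lambda_0$, and put $w=h-U$. By \eqref{equil},
\begin{equation}\label{weq}
(-\Delta)^mw=p-\vartheta\delta_0\quad\text{in }B_1.
\end{equation}
The first lemma shows that a positive solution hardly moves near the origin. It depends on the sign of the Dirac mass.

\begin{lemma}\label{lem:local}
For every $k>0$ there is $C_k$ such that for all $T<T_1$
\[
\sup_{t\leq T}\norm{w(t)}_{H^m(B_{1/2})}^2+\int_0^T\!\!\int_{B_{1/2}}\frac{|q|^2}{M(h)}\,dx\,dt\leq C_k\big(\vartheta^2\lambda^2+T^k\big).
\]
\end{lemma}

\begin{proof}
For $j\geq0$ let $B^j$ be the ball of radius $\frac12+2^{-j-1}$. Let $Z_j$ denote the left hand side with $B^j$ in place of $B_{1/2}$. Then $Z_0\leq C$ by \eqref{basic}. It suffices to prove
\begin{equation}\label{iter}
Z_{j+1}\leq C_j\big(\vartheta^2\lambda^2+T^{1/(2m+2)}Z_j\big)
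\end{equation}
and to iterate finitely many times.

Take $\zeta\in C_c^\infty(B^j)$ with $\zeta\geq0$ and $\zeta=1$ on $B^{j+1}$. Let $\mathcal A$ be an open annulus that contains the support of $\nabla\zeta$ and is compactly contained in $B^j\setminus\overline{B}_{1/2}$. We define
\[
\mathcal E(t)=\frac12\int\zeta|\nabla^mw|^2\,dx+\vartheta h(t,0).
\]
Both terms are non-negative. By Lemma~\ref{lem:data}(b) and \eqref{param}, $\mathcal E(0)\leq C\vartheta^2\lambda^2$. Testing \eqref{weq} with $\zeta\partial_th$ gives
\[
\int\nabla^mw:\nabla^m(\zeta\partial_th)\,dx+\vartheta\,\partial_th(t,0)=-\int\zeta\frac{|q|^2}{M(h)}\,dx+\int p\,q\cdot\nabla\zeta\,dx.
\]
The left hand side differs from $\frac d{dt}\mathcal E$ by terms in which at least one derivative falls on $\zeta$. Since $\partial_th=-\divg q$, these terms contain at most $m$ derivatives of $q$, which we remove by integration by parts. As $p=(-\Delta)^mw$ on $\mathcal A$, we obtain
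\begin{equation}\label{locen}
\frac d{dt}\mathcal E+\int\zeta\frac{|q|^2}{M(h)}\,dx\leq C_j\norm{q}_{L^2(B^j)}\norm{w}_{H^{2m}(\mathcal A)}.
\end{equation}

On $B^j\setminus\overline B_{1/2}$ we have $(-\Delta)^m\nabla w=-q/M(h)$ and $M(h)\geq c$. Interior elliptic estimates bound $\norm{w}_{H^{2m+1}(\mathcal A)}$ by $C_j(\norm{q}_{L^2(B^j)}+\norm{w}_{H^m(B^j)})$. By interpolation,
\[
\norm{w}_{H^{2m}(\mathcal A)}\leq C_j\norm{w}_{H^m(B^j)}^{\frac1{m+1}}\big(\norm{q}_{L^2(B^j)}+\norm{w}_{H^m(B^j)}\big)^{\frac m{m+1}}.
\]
By H\"older's inequality, the time integral of the right hand side of \eqref{locen} is at most $C_jT^{1/(2m+2)}Z_j$. This bounds $\nabla^mw$ and the dissipation on $B^{j+1}$ as required in \eqref{iter}.

For the lower derivatives we use, on $B=B^{j+1}$, the inequality $\norm{w}_{H^m(B)}\leq C(\norm{\nabla^mw}_{L^2(B)}+\norm{w}_{H^{-1}(B)})$. Together with
\[
\norm{w(t)-w(0)}_{H^{-1}(B)}\leq\int_0^T\norm{q}_{L^2(B)}\,dt\leq C(TZ_j)^{1/2},
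\]
this proves \eqref{iter}.
\end{proof}

The entropy balance involves $m+1$ derivatives of $w$. We gain the missing derivative from the dissipation. Set
\begin{equation}\label{alphaT}
\alpha=\begin{cases}5-2n&\text{in case (S) with }n>2,\\ 1&\text{otherwise,}\end{cases}\qquad T=\lambda^{\alpha/2},\qquad W(t)=\norm{w(t)}_{H^{m+1}(B_{1/4})}.
\end{equation}
Note that $0<\alpha\leq1$, so $\lambda\leq T^2$. We also put $\varphi=\chi(8\,\cdot)\in C_c^\infty(B_{1/4})$.

\begin{lemma}\label{lem:gain}
If $T<T_1$, then
\[
\int_0^T\big(W^2+\norm{q}_{L^2(B_{1/2})}^2\big)\,dt\leq C\vartheta^2T^4.
\]
\end{lemma}

\begin{proof}
We take $k=10/\alpha$ in Lemma~\ref{lem:local}. Then $T^k=\lambda^5\leq C\vartheta^2\lambda^2$, so
\begin{equation}\label{small}
\sup_{t\leq T}\norm{w}_{H^m(B_{1/2})}^2+\int_0^T\!\!\int_{B_{1/2}}\frac{|q|^2}{M(h)}\,dx\,dt\leq C\vartheta^2\lambda^2\leq C\vartheta^2T^4.
\end{equation}
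This contains the estimate for $q$.

Let $f\in C_c^\infty(B_{1/2};\R^d)$ with $\norm{f}_{H^m}\leq1$. We write $f=f_1+f_2$, where $f_1=\varphi\,(f(0)+\nabla f(0)x)$. Since $H^m\subset C^1$, each derivative of $f_1$ is bounded by a constant. The field $f_2$ vanishes at the origin together with its gradient, so the Dirac mass in \eqref{weq} does not act on it. Hence
\begin{equation}\label{dual}
\big|\langle\nabla(-\Delta)^mw,f\rangle\big|\leq C\norm{w}_{L^2(B_{1/2})}+\int_{B_{1/2}}\frac{|q||f_2|}{M(h)}\,dx.
\end{equation}
In case (H) we have $|f_2|\leq C|x|^2$, because $H^m\subset C^2$. Moreover $|x|^4/M(h)\leq C|x|^{4-2n}$ is integrable, because $n<2+\frac d2$. In case (S), Hardy's inequality gives $\norm{f_2/x^2}_{L^2}\leq C$. Thus the last integral in \eqref{dual} is at most $CY^{1/2}$, where
\[
Y=\int_{B_{1/2}}\frac{|q|^2}{M(h)}\,dx\quad\text{in case (H)},\qquad Y=\int_{B_{1/2}}\varrho^{4-4n}q^2\,dx\quad\text{in case (S)}.
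\]
This bounds $(-\Delta)^m\nabla w$ in $H^{-m}(B_{1/2})$. By interior elliptic estimates,
\[
W^2\leq C\big(Y+\norm{w}_{H^m(B_{1/2})}^2\big).
\]
In case (H), and in case (S) with $n\leq2$, the lemma now follows from \eqref{small}.

It remains to treat case (S) with $2<n<\frac52$, where $\vartheta=\vartheta_0$ is a fixed constant. Lemma~\ref{lem:gap}(i) with $\beta=n-2$ gives $|b|\leq Cr^{n-1}(1+N)$. With \eqref{taylor} this yields
\[
\int_{B_{1/2}}\varrho^{-2n-1}q^2\,dx\leq Cb^2r^{2-2n}+CN^2\int_{B_{1/2}}\varrho^{4-2n}\,dx\leq C(1+N^2).
\]
The right hand side has a bounded time integral by Theorem~\ref{thm:reg}. We have $4-4n=-2n\alpha-(2n+1)(1-\alpha)$. H\"older's inequality in space and time and \eqref{small} therefore give
\[
\int_0^TY\,dt\leq C\Big(\int_0^T\!\!\int_{B_{1/2}}\varrho^{-2n}q^2\,dx\,dt\Big)^\alpha\leq C\lambda^{2\alpha}\leq C\vartheta^2T^4.\qedhere
\]
\end{proof}

\section{The touchdown result}\label{sec:touch}
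\subsection{The entropy of the gap}
Let $G$ be given by \eqref{G}, where $A$ is an upper bound for $h$ and $U$ that does not depend on $\lambda$ and $\eps$. Put $\nu=\max\{1,n-1\}$. By \eqref{mob},
\begin{equation}\label{Gprime}
|G'(s)|\leq Cs^{-\nu},\qquad G(s)\leq Cs^{1-\nu}\log(A/s).
\end{equation}
Since $n<2+\frac d2$, we have $2\nu-2<d$. Hence $|x|^{2-2\nu}$, $G(U)$ and $G(h_0-\eps)$ are integrable near the origin. The function $h_0-\eps$ does not depend on $\eps$. By monotone convergence we can therefore choose, for each $\lambda$, a value $\eps\in(0,\vartheta\lambda^2]$ with
\begin{equation}\label{epschoice}
\int\varphi\big(G(h_0-\eps)-G(h_0)\big)\,dx\leq\vartheta\lambda.
\end{equation}
We make this choice and consider the local entropy
\[
S(t)=\int\varphi\,G(h(t))\,dx.
\]

\begin{lemma}\label{lem:entropy}
For $\lambda\leq\lambda_0$ and $t<T_1$,
\begin{align}
\frac d{dt}S&\geq\vartheta-C\big(\norm{q}_{L^2(B_{1/2})}+W+W^2\big),\label{lower}\\
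S(t)-S(0)&\leq C\big(W(t)+\vartheta\lambda\big).\label{upper}
\end{align}
\end{lemma}

\begin{proof}
By \eqref{eq} and $G''=1/M$,
\[
\frac d{dt}S=\int G'(h)\,q\cdot\nabla\varphi\,dx-\int\nabla p\cdot\varphi\nabla h\,dx.
\]
On the support of $\nabla\varphi$ we have $h\geq c$, so the first term is bounded by $C\norm{q}_{L^2(B_{1/2})}$. In the second term we insert \eqref{weq} and find
\[
-\int\nabla p\cdot\varphi\nabla h\,dx=\vartheta\,\Delta h(t,0)-\langle\nabla(-\Delta)^mw,\varphi\nabla h\rangle.
\]
By \eqref{parab}, $\Delta h(t,0)\geq1$. The last pairing is bounded by $CW\norm{\varphi\nabla h}_{H^m}\leq CW(1+W)$, since $U$ is bounded in $H^{m+1}$. This proves \eqref{lower}.

Next, $w(t,0)>0$, $\nabla w(t,0)=0$ and $H^{m+1}\subset C^2$. Hence $U-h\leq CW|x|^2$ on $B_{1/4}$. Since $G$ is convex and non-increasing, \eqref{parab} and \eqref{Gprime} give
\[
G(h)-G(U)\leq|G'(h)|\,(U-h)\leq CW|x|^{2-2\nu}.
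\]
In the same way, Lemma~\ref{lem:data} gives
\[
G(U)-G(h_0-\eps)\leq|G'(U)|\,|h_0-\eps-U|\leq C\vartheta\lambda|x|^{2-2\nu}.
\]
We integrate both inequalities against $\varphi$ and add \eqref{epschoice}. This proves \eqref{upper}.
\end{proof}

\subsection{Proof of Theorems~\ref{thm:six} and~\ref{thm:sharp}}
In case (H), positivity for $n\geq2+\frac d2$ is Proposition~\ref{prop:pos}. So let $0<n<2+\frac d2$, in either case (S) or case (H). Take $\lambda\leq\lambda_0$ so small that $T=\lambda^{\alpha/2}<T_0$. Let $h_0$ be given by \eqref{data} and \eqref{epschoice}.

Suppose that $T_*>T$. Then $T<T_1$, and Lemma~\ref{lem:gain} provides a time $t_1\in[T/2,T]$ with $W(t_1)\leq C\vartheta T^{3/2}$. By \eqref{upper} and $\lambda\leq T^2$,
\[
S(t_1)-S(0)\leq C\vartheta T^{3/2}.
\]
On the other hand, we can integrate \eqref{lower} over $(0,t_1)$. Lemma~\ref{lem:gain} and the Cauchy-Schwarz inequality give
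\[
S(t_1)-S(0)\geq\tfrac12\vartheta T-C\vartheta T^{5/2}.
\]
Dividing by $\vartheta T$, we find $1\leq CT^{1/2}$ with $C$ independent of $\lambda$. This is false for small $\lambda$.

Hence $T_*\leq T<T_0$ for all sufficiently small $\lambda$. In particular $T_1=T_*$, so Theorem~\ref{thm:reg} holds on the whole interval of existence. By \eqref{C2}, $h(t)$ converges in $C^2(\T)$ to a function $h_*$ as $t\to T_*$. By \eqref{parab}, $h_*\geq c|x|^2$. By Lemma~\ref{lem:basic}, $\min h_*=0$, and therefore $h_*(0)=0$. \qed

\end{document}
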